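\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\X}{\mathfrak X_A}
\newcommand{\Z}{\mathfrak Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\title{Uniform Roe Algebras, Reduced Products and Other\\ Compactly Spanned Algebras as Calkin Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tarbard's thesis ends by asking which Banach algebras can be realised as the Calkin algebra of a Banach space. We give a sufficient condition which asks neither for separability nor for finite-dimensional quotients. Suppose that a closed unital algebra of operators on a separable Banach space is spanned by an absolutely convex set that is compact in the strong operator topology. Then it is isometrically the Calkin algebra of a separable reflexive space. The same holds for unital subalgebras of reduced products of finite-dimensional algebras that are spanned by a coordinatewise compact, absolutely convex set.

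The theorem applies to all uniform Roe algebras, all reduced products of matrix algebras, the measure algebras of second countable locally compact groups and a non-separable simple nuclear $C^*$-algebra. Separable algebras are the special case of a norm compact spanning set. We also show that ZFC does not decide whether all ultrapowers of $C(2^{\N})$ are Calkin algebras of separable spaces.
\end{abstract}

\section{Introduction}

\subsection{Historical background}

The Calkin algebra $\cL(X)/\cK(X)$ records the operators on a Banach space $X$ up to compact perturbation. Gowers and Maurey \cite{GM1,GM2} showed how to prescribe the operators on a space up to strictly singular perturbation. Argyros and Haydon \cite{AH} then constructed a space with one-dimensional Calkin algebra. Tarbard \cite{Ta1,Ta2} adapted their construction to obtain the algebras $\mathbb R[t]/(t^k)$ and $\ell_1(\N_0)$, and asked which other Banach algebras occur.

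Several classes have since been added: finite-dimensional semisimple algebras \cite{KL}, $C(K)$ for countable and then for all metrisable compact $K$ \cite{MPZ,Mo}, algebras of diagonal operators \cite{MPT,MPB}, and the unitisation of $\cK(c_0)$ \cite{MP}. Motakis asked about non-separable $C(K)$ spaces, semigroup algebras and non-commutative $C^*$-algebras \cite[Problems 2--4]{Mo}. The closest results to ours are those of Liu and Shen \cite{LS1,LS2}. They realised every bounded inverse limit of finite-dimensional algebras, including $\ell_\infty$ and $H^\infty$, and certain triangular algebras built from dual spaces. Every algebra on this list has a non-zero finite-dimensional representation.

Some restriction on the algebra is needed. Horv\'ath and Kania \cite{HK} found algebras of density continuum that are not Calkin algebras of separable spaces, and Acuaviva and Acuaviva \cite{AA} found one that is not a Calkin algebra at all.

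The realisations above rest on the Bourgain--Delbaen construction. Very recently Wang and Zhu \cite{WZ} obtained a reflexive space with the scalar-plus-compact property by a different method. We show that their method can be made to carry the action of a large algebra.

\subsection{Overview of the paper}

Section \ref{s:main} states the main theorem and Section \ref{s:cor} gives its consequences. The remaining sections contain the proof.

Section \ref{s:prelim} gives the form of the Odell--Schlumprecht distortion theorem \cite{OS} that we need. In Section \ref{s:con} we replace the algebra by an increasing sequence of compact semigroups and define a norm for which they act contractively. The norm is an $\ell_2$-sum of seminorms, defined by chains of functionals coded as in \cite{MR,GM1}. This form of norm, the use of the Odell--Schlumprecht sets, and the two rounds of averaging in Section \ref{s:dep} are adapted from \cite{WZ}. We prove all the estimates, because we need them uniformly over a semigroup. We also use the interpolation method of \cite{DFJP}, in the diagonal form of \cite{AF}. Producing compact operators by smoothing in an extra variable is in the spirit of Willis \cite{Wi}.

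Section \ref{s:op} first shows that an operator is close, at each remote vector, to some element of the algebra. This strategy comes from \cite{GM2} and \cite[Chapter 4]{Ta2}. One must then find a single element that works for all remote vectors. Those papers use witnesses placed far apart, which is not possible in a reduced product, where different coordinates carry unrelated information. We use random vectors in modules of high multiplicity instead. Comparing arbitrary vectors with special ``probe'' vectors is an idea of Liu and Shen \cite{LS1}. The new ingredients are the semigroups of Proposition \ref{semigroup} and the random probes of Lemma \ref{random}.

\subsection{Notation and Elementary Definitions}

Scalars are real or complex, and units of Banach algebras have norm one. We write $\|T\|_e$ for the norm of $T$ in the Calkin algebra. Given Banach algebras $A_i$, we write $\prod A_i$ for the bounded sequences and $\bigoplus A_i$ for the null sequences. The \emph{reduced product} $\prod A_i/\bigoplus A_i$ has norm $\limsup\|a_i\|$. A set \emph{spans} a space if its linear span is dense.

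On bounded sets of operators on a separable space, the strong operator topology is metrisable and multiplication is jointly continuous. The closed absolutely convex hull of a compact set is compact. We use the minimax theorem \cite{Fan} in the following form. If $K$ is compact and convex, $\Phi$ is convex, and $F\colon K\times\Phi\to\mathbb R$ is affine in each variable and continuous in the first, then $\min_K\sup_\Phi F=\sup_\Phi\min_K F$.

A scalar sequence is \emph{positive} if its terms are non-negative. Products, roots and inequalities of sequences are taken coordinatewise. For $\alpha,\beta\in\ell_2$ we write $\alpha\le_\ve\beta$ if $\|(\alpha-\beta)^+\|_2\le\ve$. Vectors are \emph{successive} if they are supported in successive finite intervals.

\section{The Main Theorem}\label{s:main}

\begin{thm}\label{main}
Let $A$ be a Banach algebra of one of the following two kinds.
\begin{enumerate}
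\item[(a)] $A$ is a closed subalgebra of $\cL(Y)$ containing the identity, where $Y\ne0$ is a separable Banach space. It is spanned by an absolutely convex set $C$ that is compact in the strong operator topology.
\item[(b)] $A$ is a closed subalgebra of $\prod A_i/\bigoplus A_i$ containing the identity, where the $A_i$ are finite-dimensional unital Banach algebras. It is spanned by the image of a bounded absolutely convex set $C\subseteq\prod A_i$ that is compact in the product topology.
\end{enumerate}
Then there is a separable reflexive Banach space $\X$ whose Calkin algebra is isometrically isomorphic to $A$ as a unital Banach algebra.
\end{thm}

One may allow countably many sets $C_n$ in place of $C$. Indeed, after scaling them into the unit ball, we can take $C=\{\sum2^{-n}c_n:c_n\in C_n\}$.

\section{Corollaries of the Main Theorem}\label{s:cor}

In this section ``is a Calkin algebra'' means ``is isometrically the Calkin algebra of a separable reflexive space''.

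\subsection{Operator algebras}

The \emph{uniform Roe algebra} of a countable metric space $S$ of bounded geometry is the norm closure of the operators of finite propagation on $\ell_2(S)$.

\begin{cor}
Every uniform Roe algebra is a Calkin algebra.
\end{cor}
\begin{proof}
The contractions of propagation at most $n$ form a strongly closed absolutely convex set. They map each basis vector into a fixed finite-dimensional space, so the set is strongly compact.
\end{proof}

\begin{cor}
Some non-separable simple nuclear $C^*$-algebra is a Calkin algebra.
\end{cor}
\begin{proof}
Let $U$ be an irrational rotation acting on $L_2(\mathbb T)$. Let $A$ be spanned by the operators $M_fU^n$, where $M_f$ is multiplication by a function of bounded variation. By Helly's theorem, for each $n$ the operators with $f$ in the unit ball of $BV$ form a strongly compact set. So (a) applies.

The $M_f$ span $C(K)$, where $K$ is the circle with every point doubled. The rotation acts freely and minimally on $K$, so $C(K)\rtimes\mathbb Z$ is simple \cite{AS}, and hence equals $A$. It is nuclear because $\mathbb Z$ is amenable, and non-separable because $K$ is not metrisable.
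\end{proof}

\subsection{Convolution algebras, function algebras and dual algebras}

\begin{cor}
Each of the following is a Calkin algebra:
\begin{enumerate}
\item the measure algebra of a second countable locally compact group $G$;
\item the algebra of bounded uniformly continuous functions on a separable metric space;
\item a unital Banach algebra $A=E^*$, with $E$ separable, whose multiplication is jointly weak$^*$ continuous on the unit ball;
\item a separable unital Banach algebra.
\end{enumerate}
\end{cor}
\begin{proof}
(1) The measure algebra acts isometrically on $L_1(G)$. Translation is norm continuous on $L_1(G)$, so the measures of norm at most one on a given compact set form a strongly compact set.

(2) Let the algebra act diagonally on $\ell_2(S)$, where $S$ is countable and dense. The $1$-Lipschitz functions bounded by $1$ form a strongly compact spanning set.

(3) The formula $\langle b,a\cdot e\rangle=\langle ba,e\rangle$ defines an isometric action on $E$. Since multiplication is uniformly weak$^*$ continuous on the ball, $a\mapsto a\cdot e$ is weak$^*$-to-norm continuous there. Take $C$ to be the ball.

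(4) Use the left regular representation, and the closed absolutely convex hull of a null sequence that spans the algebra.
\end{proof}

Part (3) contains the inverse limits of \cite{LS1}. Part (4) answers Tarbard's question for separable algebras.

\subsection{Reduced products and the Continuum Hypothesis}

Taking $C$ to be the unit ball in (b) gives the following.

\begin{cor}\label{redprod}
Every reduced product of finite-dimensional unital Banach algebras is a Calkin algebra. In particular, so is $\prod M_{k(i)}/\bigoplus M_{k(i)}$ for every sequence $(k(i))$.
\end{cor}

\begin{cor}
The Continuum Hypothesis holds if and only if every ultrapower of $C(2^{\N})$ by a free ultrafilter on $\N$ is isomorphic to the Calkin algebra of a separable Banach space.
\end{cor}
\begin{proof}
Such an ultrapower is spanned by its idempotents, which form the corresponding ultrapower of the countable atomless Boolean algebra. Under the Continuum Hypothesis this Boolean ultrapower is isomorphic to $\mathcal P(\N)/\mathrm{Fin}$, by Parovi\v cenko's theorem. The algebra is then $\ell_\infty/c_0$, and Corollary \ref{redprod} applies.

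If the Continuum Hypothesis fails, a countable structure with unstable theory has $2^{\mathfrak c}$ non-isomorphic ultrapowers \cite{FS}. This applies to the atomless Boolean algebra. As in \cite{HK}, we conclude by noting that there are only $\mathfrak c$ separable Banach spaces up to isometry.
\end{proof}

\section{Preliminary Results}\label{s:prelim}

The next proposition is a form of the theorem of Odell and Schlumprecht \cite{OS}. We need the lengths $L_p$ to be independent of the vectors, as in \cite[Sections 2--3]{WZ}, and we include a proof.

\begin{prop}\label{OS}
There are positive integers $n_h$ and $L_p$, and sets $\Lambda_h$ $(h\ge1)$ and $\Omega_p$ $(p\ge2)$ of finitely supported positive vectors in the unit ball of $\ell_2$, with the following properties.
\begin{enumerate}
\item Each $\alpha\in\Lambda_h$ is supported after $h$. If $\alpha'\in\Lambda_{h'}$ with $h'>h$, then $\langle\alpha,\alpha'\rangle\le2^{-h}$.
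\item If $w_1,\dots,w_{L_p}$ are successive positive unit vectors, there is a set $I$ with $|I|\ge p$ and $|I|^{-1/2}\sum_{i\in I}w_i\in\Omega_p$.
\item If $P$ is infinite and the vectors $w_p\in\Omega_p$ $(p\in P)$ are successive, then for each $h$ there is $I\subseteq P$ with $|I|=n_h$ and $n_h^{-1/2}\sum_{p\in I}w_p\in\Lambda_h$.
\end{enumerate}
\end{prop}

Put $m_j=2^{2^{2^j}}$ and $n_j=m_{j+1}=m_j^{\log_2m_j}$. Let $|\cdot|$ be the mixed Tsirelson norm on $c_{00}$ satisfying
\[
|u|=\max\Big\{\|u\|_\infty,\ \sup_jm_j^{-1}|u|_{n_j}\Big\},\qquad |u|_p=\sup\sum_{l\le p}|E_lu|,
\]
where the last supremum is over successive intervals $E_1,\dots,E_p$. It is $1$-unconditional and at most the $\ell_1$-norm. Write $|\cdot|^*$ for the dual norm.

A \emph{$p$-pair} is a pair $(u,v)$ of positive vectors with the same finite support, such that $|u|\le1$, $|u|_p\le2$ and $|v|^*\le1$. A successive family $(u_s,v_s)_{s\le n_h}$ is \emph{$h$-rapid} if there are $h\le j_1<j_2<\cdots$ such that $(u_s,v_s)$ is an $n_{j_s}$-pair and $\sum_{s'<s}\|u_{s'}\|_1\le m_{j_s}$ for each $s$. For such a family put $U=\sum u_s$ and $V=\sum v_s$.

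\begin{lem}\label{rapid}
For an $h$-rapid family, $|U|\le4n_h/m_h$, and $|U|_{n_i}\le2m_i+2n_h$ for all $i$.
\end{lem}
\begin{proof}
Let $I$ be an interval of $k$ indices and $U_I=\sum_{s\in I}u_s$. Fix $i$. Each term with $j_s\ge i$ has $|u_s|_{n_i}\le2$. The last term with $j_s<i$ has $|u_s|_{n_i}\le m_i$, and the sum of its predecessors has $\ell_1$-norm at most $m_i$. Hence
\begin{equation}\label{eq:rapid}
|U_I|_{n_i}\le2m_i+2k.
\end{equation}

Define $\tau\in(0,1)$ by $m_h^{1-\tau}=2$, and let $\chi(k)=2k/m_h+2k^\tau$. We prove $|U_I|\le\chi(k)$ by induction on $k$. For $i\ge h$, \eqref{eq:rapid} gives $m_i^{-1}|U_I|_{n_i}\le\chi(k)$.

For $i<h$, consider a partition of $\N$ into at most $n_i\le m_h$ intervals $E_l$. If one of them contains $\supp U_I$, then $m_i^{-1}\sum|E_lU_I|\le|U_I|/16$. Otherwise the induction hypothesis applies to the $k_l$ terms lying inside each $E_l$. At most $\min(k,m_h)\le2k^\tau$ terms are split, and each contributes at most $2$. Also $\sum k_l^\tau\le2k^\tau$ by H\"older's inequality. So $\sum|E_lU_I|\le2k/m_h+8k^\tau\le m_i\chi(k)$.

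This completes the induction. Finally $n_h^{1-\tau}=m_h$, so $\chi(n_h)=4n_h/m_h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{OS}]
Let $\Lambda_h$ consist of the finitely supported positive vectors in the unit ball which are supported after $h$ and lie within $2^{-h-2}$ of $\sqrt{UV/n_h}$ for some $h$-rapid family. Note that $\|\sqrt{UV/n_h}\|_2\le1$. Let $\Omega_p$ consist of the positive unit vectors $w$ that lie within $1/p$ of $\sqrt{uv}$, for some $p$-pair with the same support as $w$. Part (3) follows by choosing the elements of $I$ to increase fast enough.

(1) Take an $h$-rapid and an $h'$-rapid family, the second marked with primes. Lemma \ref{rapid} gives
\[
\langle V',U\rangle\le|U|_{n_{h'}}\le4m_{h'},\qquad\langle V,U'\rangle\le m_h|U'|\le4m_hn_{h'}/m_{h'}.
\]
By the Cauchy--Schwarz inequality,
\[
\big\langle\sqrt{UV/n_h},\sqrt{U'V'/n_{h'}}\big\rangle^2\le\frac{\langle V',U\rangle\langle V,U'\rangle}{n_hn_{h'}}\le\frac{16m_h}{n_h}\le4^{-h-1}.
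\]
Allowing for the two perturbations gives (1).

(2) For a finitely supported probability vector $\mu$, let $H(\mu)$ be the maximum of $\sum\mu\log v$ over positive $v$ with $|v|^*\le1$. Let $v_\mu$ be a maximiser with the same support as $\mu$. Differentiating along a segment from $v_\mu$ shows that $\sum\mu v/v_\mu\le1$ for each competitor $v$. Thus $|\mu/v_\mu|\le1$.

Since $\log n_j/\log m_j\to\infty$, we can choose $j$ and $k$ with $L_p:=p^k\le n_j$ and $\log m_j\le k/p^2$. Put $\mu_i=w_i^2$. The vector $m_j^{-1}\sum v_{\mu_i}$ has dual norm at most one, so
\[
\frac1{L_p}\sum_iH(\mu_i)-H\Big(\frac1{L_p}\sum_i\mu_i\Big)\le\log m_j.
\]
Divide $\{1,\dots,L_p\}$ into $p$ equal intervals, divide each of these likewise, and so on for $k$ levels. The left side telescopes over the levels. Hence some interval $I$, with average $\mu$ and with averages $\nu_1,\dots,\nu_p$ over its $p$ parts, satisfies $p^{-1}\sum H(\nu_l)-H(\mu)\le p^{-2}$.

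Let $v=v_\mu$ and $u=p^{-1}\sum\nu_l/v_{\nu_l}$. Any $p$ successive intervals cut the $p$ summands of $u$ into fewer than $2p$ pieces, so $(u,v)$ is a $p$-pair. Since $\sum uv\le1$ and $2(1-\sqrt t)\le-\log t$,
\[
\|\sqrt\mu-\sqrt{uv}\|_2^2\le\sum\mu\log\frac\mu{uv}=\frac1p\sum_lH(\nu_l)-H(\mu)\le p^{-2}.
\]
So $\sqrt\mu=|I|^{-1/2}\sum_Iw_i$ belongs to $\Omega_p$.
\end{proof}

We call $h$ a \emph{label}. For positive $\beta\in\ell_2$ put $\gamma_h(\beta)=\sup\{\langle\alpha,\beta\rangle:\alpha\in\Lambda_h\}$. By (1), a sum of $K$ vectors with distinct labels has norm at most $\sqrt{3K}$. Consequently
\begin{equation}\label{eq:bessel}
\#\{h:\gamma_h(\beta)\ge\eta\}\le3\|\beta\|_2^2/\eta^2.
\end{equation}

\section{The Basic Construction}\label{s:con}

\subsection{Compact semigroups}

We treat the two cases of Theorem \ref{main} together. In case (b), let $A_i$ act on $Y_i=A_i$ by left multiplication, and put $\xi_i=1$. In case (a), let every $Y_i$ be the injective tensor product of $Y$ with $L_2[0,1]$, and let $(\xi_i)$ be dense in its unit sphere. We then identify $a\in A$ with the constant sequence $(a\otimes I)$.

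Let $\cP=\prod\cL(Y_i)$. Its bounded sets carry the product of the strong operator topologies. Let $q$ be the quotient map onto the reduced product, and let $p_k(b)=\sup_{i\ge k}\|b_i\|$, a lower semicontinuous seminorm. In both cases $A$ is now spanned by $q(C)$, where $C\subseteq\cP$ is compact and absolutely convex. We scale $C$ into the unit ball.

\begin{lem}\label{bary}
If $S$ is a compact subset of the unit ball of $\cP$ and $q(S)\subseteq A$, then $q$ maps the closed convex hull of $S$ into $A$.
\end{lem}
\begin{proof}
Fix $\ve>0$. Let $F_l$ be the set of $b$ in the unit ball such that $p_l(b-c)\le\ve$ for some $c\in lC$. These sets are closed, convex and increasing, and they cover $S$. A point $b$ of the hull is the barycentre of a probability measure on $S$, and some $F_l$ has measure at least $1-\ve$. So $b$ is within $2\ve$ of $F_l$ in norm, and $\dist(q(b),A)\le3\ve$.
\end{proof}

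In case (a), let $J=I\otimes J_0$, where $J_0$ is the Volterra integration operator. Then $J$ is quasi-nilpotent and has dense range. Since $\re\langle J_0f,f\rangle\ge0$, we have for $t>0$
\begin{equation}\label{eq:volt}
\|(1+tJ)^{-1}\|\le1,\qquad\|(1+tJ)^{-1}J\|\le2/t.
\end{equation}
It follows that $(1+tJ)^{-1}\to0$ strongly as $t\to\infty$.

Define $e_k\in\cP$ as follows. Its $i$th coordinate is $1$ for $i\ge k$. For $i<k$ it is $0$ in case (b), and $(1+t_kJ)^{-1}$ in case (a), where $t_k$ is chosen below. Put $\theta_k=1-2^{-k}$.

\begin{prop}\label{semigroup}
One can choose the $t_k$, and compact subsets $\Delta_0,\Delta_1,\dots$ of the unit ball of $\cP$, so that the following hold. Here $D_k$ is the closed absolutely convex hull of $\Delta_0\cup\dots\cup\Delta_k$, and $\mathcal A=\bigcup_k\operatorname{span}D_k$.
\begin{enumerate}
\item $D_k$ is a compact semigroup containing $1$. It commutes with every $e_l$, and in case (a) its coordinates commute with $J$.
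\item $\sup_{a\in\Delta_k}\|a_iy\|\to0$ as $k\to\infty$, for every $i$ and every $y\in Y_i$.
\item If $b\in kD_{k-1}$ and $p_k(b)\le\theta_k$, then $e_kb\in\Delta_k$. In particular $\theta_ke_k\in\Delta_k$.
\item $q(\mathcal A)$ is a dense subalgebra of $A$.
\item $p_m(b)=\sup_{i\ge m}\|b_i\xi_i\|$ for $b\in D_m$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Delta_0$ consist of the scalars of modulus at most one. Given $D_{k-1}$, consider the compact set
\[
R_k=\{b\in k(D_{k-1}+C):p_k(b)\le\theta_k\}.
\]
We shall arrange that $\|e_kb\|\le\theta_{k+1}$ for all $b\in R_k$. Let $\Delta_k$ consist of all finite products of elements of $D_{k-1}\cup e_kR_k$ with at least one factor in $e_kR_k$. It contains $0$. The products with at most $l$ such factors form a compact set, and the others have norm at most $\theta_{k+1}^l$. So $\Delta_k$ is compact, and (1) and (3) follow.

In case (b) we have $\|e_kb\|=p_k(b)$, so nothing needs arranging, and (2) and (5) are clear.

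In case (a), induction shows that $b_i$ is independent of $i\ge k$ for $b\in D_k$. This gives (5). Call a bounded set $S\subseteq\cP$ \emph{tame} if its coordinates commute with $J$ and
\[
\lim_{t\to\infty}\sup_{b\in S}\|(1+tJ)^{-1}(b_i-b_{i'})\|=0\quad\text{for all }i,i'.
\]
The set $C$ is tame, and so is $\{e_k\}$, by \eqref{eq:volt}. Tameness passes to subsets, multiples, finite unions, sums, products and closed absolutely convex hulls. It also passes to sets in the commutant of $J$ that are uniformly approximable in norm by tame sets. By induction, $R_k$, $\Delta_k$ and $D_k$ are tame. For $b\in R_k$ and $i<k$,
\[
\|(1+tJ)^{-1}b_i\|\le\|b_k\|+\|(1+tJ)^{-1}(b_i-b_k)\|.
\]
So the required bound holds when $t_k$ is large. We also take $t_k$ so large that $\|(1+t_kJ)^{-1}\xi_l\|\le k^{-2}$ for $l\le k$. Each element of $\Delta_k$ is a contraction of the form $ce_k$ with $\|c\|\le2k$, and (2) follows.

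Finally $q(e_k)=1$, so Lemma \ref{bary} gives $q(D_k)\subseteq A$ by induction. Since $e_1=1$, the set $D_1$ contains $C/2$. This proves (4).
\end{proof}

We write $D=\bigcup D_k$.

\subsection{The coordinate spaces}

Put $d_n=2^{8^{n+1}}$, $r_n=d_n^{-1/4}$ and $r=(r_n)$. Then
\begin{equation}\label{eq:par}
\sum_nr_n\le2^{-15},\qquad\sum_{k>n}r_k\le2d_n^{-2},\qquad\sum_{k<n}d_k\le2d_n^{1/8}.
\end{equation}
Let $W_i$ be the $\ell_2$-sum of $\kappa_i=4^id_{2i}^6$ copies of $Y_i$. An element $a\in\cP$ acts on each copy by $a_i$. Let $\xi_{i,\omega}$ denote $\xi_i$ placed in the $\omega$th copy.

\begin{lem}\label{interp}
In case (a) there are equivalent norms $|\cdot|_{i,j}$ $(j\ge1)$ on $W_i$ for which $D$ acts contractively, $|J|_{i,j}\le2^{-j}$ and $|\xi_{i,\omega}|_{i,j}\le2^{-i-j}$. Moreover $\{y:\sup_j|y|_{i,j}\le1\}$ is relatively compact in $W_i$.
\end{lem}
\begin{proof}
Let $B$ be the unit ball of $W_i$. The set $K$ of all $a\xi_{i,\omega}$ with $a\in D$ is relatively compact, by Proposition \ref{semigroup}(2). Let $B_j$ and $K_j$ be the closed absolutely convex hulls of $\bigcup_{l\ge0}(2^jJ)^lB$ and $\bigcup_{l\ge0}(2^jJ)^lK$. As $J$ is quasi-nilpotent, $B_j$ is bounded and $K_j$ is compact. Both are invariant under $D$ and $2^jJ$.

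Choose $\ve_j>0$ with $\ve_jB_j\subseteq2^{-j}B$, and let $|\cdot|_{i,j}$ be the gauge of $2^{i+j}K_j+\ve_jB_j$. Its unit ball lies within $2^{-j}$ of a compact set. All the assertions follow.
\end{proof}

Put $Z_{2i-1}=W_i$. For $j\ge1$, let $Z_{2^j(2i-1)}$ be $(W_i,|\cdot|_{i,j})$ in case (a), and $0$ in case (b). Each $Z_n$ is separable, and $D$ acts on it contractively and strongly continuously. Moreover
\begin{equation}\label{eq:summable}
\sum_n\|1-e_k\|_{\cL(Z_n)}<\infty.
\end{equation}
Indeed $1-e_k$ vanishes on $W_i$ for $i\ge k$. In case (a) it equals $t_kJe_k$ on $W_i$ for $i<k$, and $e_k\in2D$.

\subsection{The norm}

Let $Z_{00}$ be the space of finitely supported sequences $x=(x_n)$ with $x_n\in Z_n$. Fix a countable dense subsemigroup $D'$ of $D$ containing $1$, and a countable norming subset of the unit ball of each $Z_n^*$. Let $\cQ$ be the span, over the algebraic scalars, of the functionals $x\mapsto\phi(ax_n)$, where $\phi$ is in the chosen subset and $a\in D'$. The set $\cQ$ is countable.

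Choose an injection $\sigma$ from the tuples $(n,g_1,\dots,g_l)$, with $l\ge0$ and $g_j\in\cQ$, into $\N$, such that
\[
\sigma(n)\ge d_n,\qquad\sigma(n,g_1,\dots,g_l)>\max\{\sigma(n,g_1,\dots,g_{l-1}),\ \max\supp g_l\}.
\]
Consider sequences $\Psi=(\psi_n)$ of seminorms on $Z_{00}$ satisfying
\begin{equation}\label{eq:apriori}
\|x_n\|\le\psi_n(x)\le\|x_n\|+2r_n\sum_{k>n}\|x_k\|.
\end{equation}
For finitely supported positive $\alpha$, write $g\prec\alpha$ if $|g(x)|\le\langle\alpha,\Psi(x)\rangle$ for all $x$. If $\alpha$ is supported after $h$, then so is $g$.

An \emph{$n$-chain} is a sequence $g_1,\dots,g_l$ in $\cQ$, with $l\le d_n$, such that
\[
g_j\prec\alpha_j\ \text{ for some }\alpha_j\in\Lambda_{h_j},\qquad\text{where }h_j=\sigma(n,g_1,\dots,g_{j-1}).
\]
We call $h_j$ the label of $g_j$. Three facts will be used repeatedly: the labels increase, $g_j$ is supported between $h_j$ and the next label, and a label determines all the earlier terms of the chain. Define
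\[
\rho_n(x)=r_n\sup\Big|\sum_{j=j_1}^{j_2}g_j(ax)\Big|,
\]
where the supremum is over all $a\in D$, all $n$-chains and all $j_1\le j_2$.

By \eqref{eq:apriori}, each term of a chain satisfies $|g_j(x)|\le2\sum\|x_k\|$. The terms are disjointly supported after $n$. So the seminorms $\max\{\|x_n\|,\rho_n(x)\}$ again satisfy \eqref{eq:apriori}. They depend monotonically on $\Psi$, and the sequences satisfying \eqref{eq:apriori} form a complete lattice. By the Knaster--Tarski theorem we may fix $\Psi$ with
\[
\psi_n(x)=\max\{\|x_n\|,\rho_n(x)\}\qquad\text{for all $n$ and $x$.}
\]

Let $\Z$ be the completion of $Z_{00}$ in the norm $\|x\|=\|\Psi(x)\|_2$, and put $\|x\|_{>m}=(\sum_{n>m}\psi_n(x)^2)^{1/2}$. The $\psi_n$ and the coordinates extend continuously to $\Z$, and
\begin{equation}\label{eq:bounds}
\Big(\sum\|x_n\|^2\Big)^{1/2}\le\|x\|\le2\sum\|x_n\|.
\end{equation}
Since $D$ is a semigroup, $\Psi(ax)\le\Psi(x)$ for $a\in D$. So $D$ acts contractively on $\Z$. By density the action is strongly continuous, and $\sup_{a\in\Delta_k}\|ax\|\to0$ for each $x\in\Z$.

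\begin{lem}\label{basic}
\begin{enumerate}
\item $\langle\alpha,\Psi(x)\rangle=\sup\{|g(x)|:g\in\cQ,\ g\prec\alpha\}$.
\item If $x\in Z_{00}$ is supported after $m\ge n$, then $\psi_n(x)\le r_n\|x\|+r_nd_n\|x\|_{>m}$.
\item On each $Z_n$, the norm of $\Z$ is a constant multiple of the original norm.
\end{enumerate}
\end{lem}
\begin{proof}
(1) In the definition of $\rho_n$ it is enough to take $a\in D'$. So each $\psi_n$ is the supremum of the moduli of the elements of $\cQ$ that it dominates. Now take linear combinations.

(2) Among the terms of a chain with label at most $m$, only the last can be non-zero at $ax$. It contributes at most $\|x\|$. Every term with a larger label contributes at most $\|x\|_{>m}$.

(3) Let $x,x'\in Z_n$ have the same original norm. We show $\psi_k(x)=\psi_k(x')$ by downward induction on $k$. This is clear for $k\ge n$. For $k<n$, only one term $g_j\prec\alpha_j$ of a $k$-chain can be non-zero at $ax$. By induction $|g_j(ax)|\le\langle\alpha_j,\Psi(x')\rangle$. For every $g\prec\alpha_j$ in $\cQ$, the sequence $g_1,\dots,g_{j-1},g$ is a $k$-chain. So (1) gives $\psi_k(x)\le\psi_k(x')$, and symmetry gives equality.
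\end{proof}

We can now define the space. In case (b) put $\X=\Z$. In case (a) put
\[
\X=\{x\in\Z:x_{2^j(2i-1)}=x_{2i-1}\text{ for all }i,j\}.
\]
This is a closed $D$-invariant subspace of $\Z$. In both cases \emph{every coordinate map $\X\to Z_n$ is compact}. In case (a) this follows from Lemma \ref{interp}.

The \emph{probe} $\hat\xi_{i,\omega}\in\X$ has $\xi_{i,\omega}$ in coordinate $2i-1$. In case (a) it also has $\xi_{i,\omega}$ in the coordinates $2^j(2i-1)$. Its other coordinates are zero. Regarding $\xi_{i,\omega}$ as a vector in $Z_{2i-1}$, Lemma \ref{interp} and \eqref{eq:bounds} give
\begin{equation}\label{eq:probe}
\|\hat\xi_{i,\omega}-\xi_{i,\omega}\|\le2^{1-i}.
\end{equation}

\section{Reflexivity and the Essential Norm}

Let $\mathcal W$ be the space of bounded sequences $w=(w_i)$ in $\Z$ each of whose coordinates tends to $0$ in norm. By \eqref{eq:bounds}, such a sequence is a null perturbation of a sequence in $Z_{00}$ whose supports tend to infinity. Fix a free ultrafilter $\mathcal U$ and put
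\[
\|w\|=\lim_{\mathcal U}\|w_i\|,\qquad\psi_n(w)=\lim_{\mathcal U}\psi_n(w_i),\qquad\psi_\infty(w)=\lim_m\lim_{\mathcal U}\|w_i\|_{>m}.
\]
Then $\|w\|^2=\sum_{n\le\infty}\psi_n(w)^2$, and Lemma \ref{basic}(2) gives
\begin{equation}\label{eq:escape}
\psi_n(w)\le r_n\|w\|+r_nd_n\psi_\infty(w).
\end{equation}

We use the following standard observation twice. Let $\Phi$ be a sequence of seminorms with $\|\Phi(w)\|_2=\|w\|$. Let $K_l$ be decreasing non-empty bounded convex sets, and put $c=\lim_l\inf_{K_l}\|w\|$. If $w^l\in K_l$ and $\|w^l\|\to c$, then $\Phi(w^l)$ converges in $\ell_2$. This follows from the parallelogram law, since $\Phi(w)+\Phi(w')\ge2\Phi(\frac12(w+w'))$.

\begin{lem}\label{escape}
If $K\subseteq\mathcal W$ is bounded and convex and $\inf_K\psi_\infty=0$, then $\inf_K\|w\|=0$.
\end{lem}
\begin{proof}
Apply the observation to $K_l=\{w\in K:\psi_\infty(w)\le1/l\}$ and $\Phi=(\psi_n)_{n\le\infty}$. The limit $\nu$ has norm $c$ and $\nu_\infty=0$. By \eqref{eq:escape}, $\nu_n\le r_nc$. So $c\le\|r\|_2c$, and $c=0$.
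\end{proof}

\begin{prop}
The space $\X$ is reflexive. A bounded sequence in $\X$ is weakly null if and only if it belongs to $\mathcal W$.
\end{prop}
\begin{proof}
Let $(x_i)$ be bounded in $\X$. By compactness of the coordinate maps, we may assume that each coordinate converges. The observation gives $y_l\in\operatorname{conv}\{x_i:i\ge l\}$ such that $\Psi(y_l)$ converges in $\ell_2$.

If $l_i,l_i'\to\infty$, then $(y_{l_i}-y_{l'_i})$ belongs to $\mathcal W$ and has $\psi_\infty=0$. By Lemma \ref{escape} its norm is zero. Hence $(y_l)$ is Cauchy. It follows that every decreasing sequence of non-empty bounded closed convex sets has non-empty intersection, which characterises reflexivity.

If $(x_i)\in\mathcal W$, the same argument gives $y_l\to0$. This applies to every subsequence, so $(x_i)$ is weakly null. The converse holds because the coordinate maps are compact.
\end{proof}

\begin{prop}\label{ess}
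\begin{enumerate}
\item For $S\in\cL(\X)$, the norm $\|S\|_e$ is the supremum of $\limsup\|Sx_l\|$ over weakly null sequences $(x_l)$ in the unit ball.
\item For such a sequence and each $m$, $\ \sup_{b\in D_m}(\|bx_l\|-p_m(b))\to0$.
\item $\|b\|_e=\|q(b)\|$ for all $b\in\mathcal A$.
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{eq:summable} and \eqref{eq:bounds}, the operator $1-e_k\colon\X\to\Z$ is a norm convergent sum of compact operators. So $1-e_k$ is compact on $\X$.

(1) The supremum is clearly at most $\|S\|_e$. Conversely, $\|S\|_e\le\|Se_k\|$. Choose unit vectors $x_k$ with $\|Se_kx_k\|\ge\|Se_k\|-1/k$. Each coordinate of $(x_k)$ is relatively compact and $e_k\to0$ strongly. So $(\theta_ke_kx_k)$ is a weakly null sequence in the unit ball, and this gives the other inequality.

(2) Let $k>m$ and $b\in D_m$. Proposition \ref{semigroup}(3) applies to $\theta_kb/(p_m(b)+1/k)$. Therefore
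\[
\|bx_l\|\le\|e_kbx_l\|+\|b(1-e_k)x_l\|\le\frac{p_m(b)+1/k}{\theta_k}+\|(1-e_k)x_l\|.
\]
Let $l\to\infty$ and then $k\to\infty$. The supremum in (2) is non-negative because $0\in D_m$.

(3) Parts (1) and (2) give $\|b\|_e\le\lim_mp_m(b)=\|q(b)\|$. The probes $\hat\xi_{i,1}$ are weakly null. By Lemma \ref{basic}(3) and \eqref{eq:probe}, $\|b\hat\xi_{i,1}\|/\|\hat\xi_{i,1}\|-\|b_i\xi_i\|\to0$. Proposition \ref{semigroup}(5) now gives the reverse inequality.
\end{proof}

\section{Averages and Dependent Sequences}\label{s:dep}

Suppose that a coordinate $\psi_n(x_i)$ stays large along a block sequence. The next lemma shows that averaging reduces it to the order of $r_n$.

\begin{lem}\label{average}
Let $(x_i)$ be a bounded successive sequence in $Z_{00}$. Let $(w_i)$ be successive positive unit vectors in $\ell_2$, and let $\nu\in\ell_2$ be positive. Suppose that $\Psi(x_i)\le_{\ve_i}\nu+w_i$, where $\ve_i\to0$. Given $L$ and $\ve>0$, there is an infinite set $P$ with the following property. If $I\subseteq P$, $1\le|I|\le L$ and $z=|I|^{-1/2}\sum_Ix_i$, then
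\[
\Psi(z)\le_\ve|I|^{-1/2}\Big(\nu+\sum_{i\in I}w_i\Big)+2\|z\|r.
\]
\end{lem}
\begin{proof}
Choose $n_0$ so that the part of $\nu$ after $n_0$ has norm at most $\ve/(4L)$, and discard finitely many $i$. On the coordinates after $n_0$, the triangle inequality then gives the assertion with error $\ve/2$. We treat the remaining coordinates one at a time, passing to an infinite subset each time. So fix $n$ and $\eta>0$. It suffices to obtain
\begin{equation}\label{eq:onecoord}
\psi_n(z)\le|I|^{-1/2}\nu_n+2r_n\|z\|+\eta+3\eta Ld_n.
\end{equation}

Choose $h_0\ge n$ so that the part of $\nu$ after $h_0$ has norm at most $\eta$. We may assume that all $x_i$ and $w_i$ are supported after $h_0$, and that $\ve_i\le\eta$. Let $H_i=\{h:\gamma_h(\Psi(x_i))\ge\eta\}$. Let $\mathcal G_i$ be the set of terms with label greater than $h_0$ which precede, in some $n$-chain, a term with label in $H_i$. By \eqref{eq:bessel} and the injectivity of $\sigma$, the sets $\mathcal G_i$ have bounded cardinality.

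If $g\prec\alpha\in\Lambda_h$ with $h>h_0$, then $|g(ax_i)|\le2\eta+\langle\alpha,w_i\rangle$ for all $a\in D$. The right side exceeds $3\eta$ for at most $\eta^{-2}$ indices $i$. Call a pair $i<i'$ \emph{bad} if $|g(ax_i)|>3\eta$ for some $g\in\mathcal G_{i'}$ and $a\in D$. The number of bad pairs with a given $i'$ is bounded independently of $i'$. By Ramsey's theorem, some infinite set $P$ contains no bad pair.

Now evaluate a segment of an $n$-chain at $az$. The terms with label at most $h_0$ contribute at most $\|z\|$, as in Lemma \ref{basic}(2), so we remove them. Let $g_{j^*}$ be the last remaining term whose label belongs to $H_{i^*}$ for some $i^*\in I$.
\begin{itemize}
\item The terms after $g_{j^*}$ (all terms, if there is no such $j^*$) are at most $\eta$ in modulus at each $ax_i$ with $i\in I$.
\item The term $g_{j^*}$ contributes at most $\|z\|$.
\item The terms before $g_{j^*}$ belong to $\mathcal G_{i^*}$, so they are at most $3\eta$ in modulus at $ax_i$ for $i\in I$ with $i<i^*$. They vanish at $ax_i$ for $i>i^*$, since they are supported before $h_{j^*}<\max\supp x_{i^*}$. Their sum at $ax_{i^*}$ has modulus at most $\psi_n(x_{i^*})/r_n\le(\nu_n+\eta)/r_n$.
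\end{itemize}
Adding these estimates gives \eqref{eq:onecoord}.
\end{proof}

\begin{prop}\label{key}
Let $T\in\cL(\X)$, let $(x_i)$ be weakly null in $\X$, and let $s,t>0$. Suppose that $f_i\in\cQ$ and $f_i\prec\beta_i$, where $\|\beta_i\|_2\le1$ and $\min\supp\beta_i\to\infty$. If
\[
\re f_i(Tx_i)\ge t\qquad\text{and}\qquad\sup_{a\in D_i}|f_i(ax_i)|\le s\qquad\text{for all }i,
\]
then $t\le2s\|T\|$.
\end{prop}
\begin{proof}
\emph{Step 1: preparation.} Rescaling multiplies $s$ and $t$ by the same factor, so we may assume that $\|x_i\|\le1/4$ and $\|\beta_i\|_2\le1/2$.

Choose $i_1<i_2<\cdots$ so that $|f_{i_l}(ax_{i_l})|\le s$ whenever $a\in\Delta_k$ with $k>i_{l+1}$. The same inequality holds by hypothesis when $k\le i_l$. So for given $a\in\Delta_k$ it fails for at most one $l$. Passing to this subsequence, we obtain
\[
\sum_i\big(|f_i(ax_i)|-s\big)^+\le1\qquad(a\in D).
\]
Indeed the left side is convex and lower semicontinuous in $a$, and depends only on the moduli of the terms.

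Pass to a further subsequence and decrease $t$ slightly. We obtain $x_i',y_i'\in Z_{00}$, with $\sum(\|x_i-x_i'\|+\|Tx_i-y_i'\|)\le1/4$, and successive intervals $E_i$ supporting $x_i'$, $y_i'$, $f_i$ and $\beta_i$, such that
\begin{equation}\label{eq:prep}
\re f_i(y_i')\ge t,\qquad\sum_i\big(|f_i(ax_i')|-s\big)^+\le2\quad(a\in D).
\end{equation}
We may also arrange that $\Psi(x_i')$ converges coordinatewise to some $\nu$, and that $\Psi(x_i')\le_{\ve_i}\nu+\Psi(x_i')|_{E_i}$ with $\ve_i\to0$. Note that $\|\nu\|_2\le1/2$. Let $w_i$ be a positive unit vector supported in $E_i$ with $w_i\ge\beta_i+\Psi(x_i')|_{E_i}$.

Below we form averages $|I|^{-1/2}\sum_I$, always applying the same average to all four of $x'$, $y'$, $f$ and $w$. Cross terms vanish because $D$ preserves supports.

\emph{Step 2: first averaging.} For $p=2,3,\dots$ in turn, apply Lemma \ref{average} with $L=L_p$ and $\ve=1/p$, and then Proposition \ref{OS}(2). This gives successive averages $x_p'',y_p'',f_p'',w_p''$ with $f_p''\prec w_p''\in\Omega_p$. The lemma gives $\|x_p''\|\le2+2\|r\|_2\|x''_p\|$, so $\|x_p''\|\le3$. Hence $\Psi(x_p'')\le_{\ve'_p}6r+w_p''$ with $\ve_p'\to0$. By \eqref{eq:prep},
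\[
\re f_p''(y_p'')\ge t,\qquad|f_p''(ax_p'')|\le s+2/p\quad(a\in D).
\]

\emph{Step 3: second averaging.} Given a label $h$, apply Lemma \ref{average} to $(x_p'')$ with $L=n_h$ and $\ve=2^{-h}$, and then Proposition \ref{OS}(3). We obtain averages $z,y,g,\alpha$, supported as far out as we please, with $g\in\cQ$, $g\prec\alpha\in\Lambda_h$ and
\begin{equation}\label{eq:exact}
\|z\|\le2,\qquad\Psi(z)\le_{2^{-h}}\alpha+10r,\qquad\re g(y)\ge t,\qquad\sup_{a\in D}|g(az)|\le s+1/h.
\end{equation}

\emph{Step 4: a dependent sequence.} Fix $n$ and put $N=d_n$. Choose successive $z_j,y_j,g_j,\alpha_j$ $(j\le N)$, supported after $N$, which satisfy \eqref{eq:exact} for the labels $h_j=\sigma(n,g_1,\dots,g_{j-1})\ge N$. Put $z=\sum z_j$ and $y=\sum y_j$. Since $g_1,\dots,g_N$ is an $n$-chain,
\[
\|y\|\ge r_nNt=tN^{3/4}.
\]

We now estimate $z$. By \eqref{eq:exact}, $\Psi(z)\le_1\sum\alpha_j+10Nr$. So \eqref{eq:par} gives $\|z\|_{>n}\le\sqrt N+2$. By Lemma \ref{basic}(2),
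\[
\psi_k(z)\le r_k\|z\|+d_k(\sqrt N+2)\qquad(k<n).
\]

It remains to consider an $n$-chain $(g_l')$, with labels $h_l'\ge N$. If $h_l'\ne h_j$, then Proposition \ref{OS}(1) and \eqref{eq:exact} give $|g_l'(az_j)|\le12\cdot2^{-N}$. These pairs contribute at most $12N^22^{-N}\le1$ in total. If $h_l'=h_j$, then $l=j$ and $g_i'=g_i$ for all $i<j$. So $g_j'=g_j$ at every coincidence of labels except possibly the last. Therefore
\[
\psi_n(z)\le r_n\big(N(s+1/N)+2+1\big).
\]

Combining these estimates with \eqref{eq:par}, we get $\|z\|\le2sN^{3/4}+O(N^{5/8})$. Now $z=\sum c_ix_i'$ and $y=\sum c_iy_i'$ with $0\le c_i\le1$. Applying $T$ to $\sum c_ix_i$ yields
\[
tN^{3/4}-1\le\|T\|\big(2sN^{3/4}+O(N^{5/8})\big).
\]
Let $n\to\infty$.
\end{proof}

\section{Operators on the Space $\X$}\label{s:op}

Fix a non-zero $T\in\cL(\X)$ and put $\lambda=2\|T\|$. Write $\pi_m(x)=\sum_{n\le m}\|x_n\|$.

\begin{thm}\label{local}
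For each $\delta>0$ and all sufficiently large $m$,
\[
\dist(Tx,\lambda D_mx)\le\delta\|x\|+m\pi_m(x)\qquad(x\in\X).
\]
\end{thm}
\begin{proof}
If the inequality holds for one $m$, it holds for all larger $m$. Suppose that it fails for each $m=i$ at a unit vector $x_i$. Then $\pi_i(x_i)\le\|T\|/i$, so $(x_i)$ is weakly null. The compact convex sets $K_i=Tx_i-\lambda D_ix_i$ are at distance at least $\delta$ from the origin.

Their product is a bounded convex subset of $\mathcal W$. By Lemma \ref{escape}, there is $\delta'>0$ such that $\psi_\infty\ge2\delta'$ on it. Hence, for each $m$, we have $\|\cdot\|_{>m}>\delta'$ on $K_i$ for $\mathcal U$-almost all $i$. Choose such an index $i(m)\ge m$, increasing in $m$.

Consider the $f\in\cQ$ with $f\prec\beta$ for some $\beta$ of norm at most one supported after $m$. This set is absolutely convex over the algebraic scalars, and it norms $\|\cdot\|_{>m}$ by Lemma \ref{basic}(1). So it is weak$^*$ dense in the set of functionals dominated by $\|\cdot\|_{>m}$. By the Hahn--Banach theorem and compactness, it contains an $f_m$ with $\re f_m>\delta'$ on $K_{i(m)}$. That is,
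\[
\re f_m(Tx_{i(m)})\ge\delta'+\lambda\sup_{a\in D_{i(m)}}|f_m(ax_{i(m)})|.
\]
Pass to a subsequence along which the supremum converges. The hypotheses of Proposition \ref{key} then hold, from some point on, with $t>\lambda s$. This is a contradiction.
\end{proof}

To replace the approximating elements by a single one, we need vectors of bounded norm spread over arbitrarily many coordinates with prescribed weights. A random choice of copies provides them. Let $\omega_i$ be uniform on $\{1,\dots,\kappa_i\}$ and let $\epsilon_i$ be uniform on $\{-1,1\}$, all independent. Since $W_i$ is an $\ell_2$-sum, the restriction of any $g\in\Z^*$ to the $\omega_i$th copy in $Z_{2i-1}$ has norm $\|g\|_{i,\omega_i}$ satisfying
\begin{equation}\label{eq:copy}
\E\|g\|_{i,\omega_i}\le2\kappa_i^{-1/2}\|g\|=2^{1-i}d_{2i}^{-3}\|g\|.
\end{equation}

\begin{lem}\label{random}
Let $(c_i)$ be finitely supported and positive, with $\sum c_i^2\le1$. Then the vector $v=\sum\epsilon_ic_i\xi_{i,\omega_i}\in Z_{00}$ satisfies $\E\|v\|\le2$.
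\end{lem}
\begin{proof}
The sequence $\beta=(\|v_n\|)_n$ is not random, and $\|\beta\|_2\le1$. Also $\psi_n(v)\le\beta_n+\rho_n(v)$.

Fix $n$ and let $H=\{h:\gamma_h(\beta)\ge1/d_n\}$. Let $\mathcal G$ be the set of terms which precede, in some $n$-chain, a term with label in $H$. This set is not random, and $|\mathcal G|\le3d_n^3$ by \eqref{eq:bessel}. Its elements have norm at most one and are supported after $n$. Since $D$ preserves each copy, \eqref{eq:copy} shows that
\[
F_n=\sum_{g\in\mathcal G}\sup_{a\in D}|g(av)|\quad\text{satisfies}\quad\E F_n\le3d_n^3\sum_{2i-1>n}2^{1-i}d_{2i}^{-3}\le6.
\]

In an $n$-chain, consider the last term with label in $H$. The earlier terms contribute at most $F_n$ at $av$. Every term satisfies $|g_j(av)|\le\gamma_{h_j}(\beta)+\sum_{k>n}\rho_k(v)$. Here $\gamma_{h_j}(\beta)\le1$ for that last term, and $\gamma_{h_j}(\beta)<1/d_n$ for the later ones (for all terms, if no label lies in $H$). Hence
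\[
\rho_n(v)\le r_n\Big(F_n+2+d_n\sum_{k>n}\rho_k(v)\Big).
\]
As $\rho_n(v)=0$ for large $n$, downward induction and \eqref{eq:par} give $\E\rho_n(v)\le9r_n$. So $\E\|v\|\le1+9\sum r_n\le2$.
\end{proof}

\begin{thm}\label{global}
For each $\delta>0$ there is $b\in\mathcal A$ with $\|T-b\|_e\le18\delta$.
\end{thm}
\begin{proof}
Take $m\ge1$ as in Theorem \ref{local}, with $5\lambda2^{-m}\le\delta$. For $x\in\X$, write $x_{[i,\omega]}\in Y_i$ for the $\omega$th component of $x_{2i-1}$. Define
\[
\tau_i=\frac1{\kappa_i}\sum_\omega(T\hat\xi_{i,\omega})_{[i,\omega]}\in Y_i.
\]
Let $\Phi$ be the convex set of finitely supported sequences $\varphi=(\varphi_i)_{i>m}$ with $\varphi_i\in Y_i^*$ and $\sum\|\varphi_i\|\le1$. Write $\varphi(\tau)=\sum\varphi_i(\tau_i)$ and $\varphi(a\xi)=\sum\varphi_i(a_i\xi_i)$.

\emph{Claim.} If $\varphi\in\Phi$, $x\in\X$, $f\in\Z^*$ and $\|x\|,\|f\|\le1$, then
\begin{equation}\label{eq:compare}
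|f(Tx)-\varphi(\tau)|\le\lambda\sup_{a\in D_m}|f(ax)-\varphi(a\xi)|+9\delta+2m\pi_m(x).
\end{equation}

To prove this, put $c_i=\|\varphi_i\|^{1/2}$. Define a random vector and a random functional by
\[
\hat v=\sum\epsilon_ic_i\hat\xi_{i,\omega_i},\qquad g(y)=\sum\epsilon_ic_i^{-1}\varphi_i(y_{[i,\omega_i]}),
\]
summing over the $i$ with $c_i\ne0$. By Lemma \ref{random} and \eqref{eq:probe}, $\E\|\hat v\|\le3$. By \eqref{eq:bounds}, $\|g\|\le1$. Moreover $\pi_m(\hat v)=0$ and $g(a\hat v)=\varphi(a\xi)$. Averaging over the signs and the copies gives
\[
\E\,(f-g)\big(T(x+\hat v)\big)=f(Tx)-\varphi(\tau).
\]
The cross terms are small. By \eqref{eq:copy} and \eqref{eq:probe},
\[
\E\sup_{a\in D}|f(a\hat v)|\le\sum_{i>m}2^{2-i},\qquad\E\sup_{a\in D}|g(ax)|\le\sum_{i>m}\E\|x_{[i,\omega_i]}\|\le\sum_{i>m}2^{-i}.
\]
The sum of these two bounds is $5\cdot2^{-m}$. Theorem \ref{local}, applied to $x+\hat v$, gives
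\[
\big|(f-g)(T(x+\hat v))\big|\le\lambda\sup_{a\in D_m}\big|(f-g)(a(x+\hat v))\big|+2\delta\|x+\hat v\|+2m\pi_m(x).
\]
Taking expectations proves the claim.

We first use \eqref{eq:compare} with $x=0$. It says that $\min_{a\in D_m}\re\big(\varphi(\tau)-\lambda\varphi(a\xi)\big)\le9\delta$ for every $\varphi\in\Phi$. By the minimax theorem there is a single $b\in\lambda D_m$ with
\begin{equation}\label{eq:b}
|\varphi(\tau)-\varphi(b\xi)|\le9\delta\qquad(\varphi\in\Phi).
\end{equation}

Now let $(x_l)$ be weakly null in the unit ball of $\X$. Choose norm-one functionals $f_l$ with $f_l((T-b)x_l)=\|(T-b)x_l\|$. The minimax theorem and Proposition \ref{semigroup}(5) give
\[
\inf_{\varphi\in\Phi}\max_{a\in D_m}\re\big(f_l(ax_l)-\varphi(a\xi)\big)=\max_{a\in D_m}\big(\re f_l(ax_l)-p_{m+1}(a)\big).
\]
The right side tends to $0$, by Proposition \ref{ess}(2). Since $D_m$ is balanced, there are $\varphi^l\in\Phi$ with
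\[
\eta_l:=\sup_{a\in D_m}|f_l(ax_l)-\varphi^l(a\xi)|\to0.
\]
By \eqref{eq:compare} and \eqref{eq:b},
\begin{align*}
\|(T-b)x_l\|&\le|f_l(Tx_l)-\varphi^l(\tau)|+|\varphi^l(\tau)-\varphi^l(b\xi)|+|\varphi^l(b\xi)-f_l(bx_l)|\\
&\le18\delta+2\lambda\eta_l+2m\pi_m(x_l).
\end{align*}
The last two terms tend to $0$, so Proposition \ref{ess}(1) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The space $\X$ is separable and reflexive. By Proposition \ref{ess}(3), the map $q(b)\mapsto b+\cK(\X)$ is a well-defined isometric unital homomorphism on $q(\mathcal A)$. Its domain is dense in $A$ by Proposition \ref{semigroup}(4). Its range is dense in the Calkin algebra by Theorem \ref{global}. It therefore extends to an isometric isomorphism of $A$ onto $\cL(\X)/\cK(\X)$.
\end{proof}

\section{Concluding Remarks}

A compactness hypothesis of this type is natural. If $X$ is separable and reflexive, the unit ball of $\cL(X)$ is compact and metrisable in the weak operator topology. So the Calkin algebra of such a space is always spanned by the image of a compact absolutely convex set. Theorem \ref{main} is a partial converse, in which the strong topology replaces the weak one.

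It is not a complete characterisation. Strong compactness makes the semigroups $D_k$ compact, and the proof also needs modules of arbitrarily large multiplicity. In particular the theorem says nothing about $\cL(\ell_2)$. Being reflexive, our spaces also leave open the questions about shift-invariant preduals of $\ell_1$ raised at the end of \cite{Ta2}.

\begin{thebibliography}{99}
\bibitem{AA} A. Acuaviva and P. Acuaviva, \emph{Mathematical discovery in the wild: AI-guided proofs in Banach space theory}, arXiv:2607.17388.
\bibitem{AS} R. J. Archbold and J. S. Spielberg, \emph{Topologically free actions and ideals in discrete $C^*$-dynamical systems}, Proc. Edinburgh Math. Soc. 37 (1994).
\bibitem{AF} S. A. Argyros and V. Felouzis, \emph{Interpolating hereditarily indecomposable Banach spaces}, J. Amer. Math. Soc. 13 (2000).
\bibitem{AH} S. A. Argyros and R. G. Haydon, \emph{A hereditarily indecomposable $\mathcal L_\infty$-space that solves the scalar-plus-compact problem}, Acta Math. 206 (2011).
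\bibitem{DFJP} W. J. Davis, T. Figiel, W. B. Johnson and A. Pe{\l}czy\'nski, \emph{Factoring weakly compact operators}, J. Funct. Anal. 17 (1974).
\bibitem{Fan} K. Fan, \emph{Minimax theorems}, Proc. Nat. Acad. Sci. U.S.A. 39 (1953).
\bibitem{FS} I. Farah and S. Shelah, \emph{A dichotomy for the number of ultrapowers}, J. Math. Log. 10 (2010).
\bibitem{GM1} W. T. Gowers and B. Maurey, \emph{The unconditional basic sequence problem}, J. Amer. Math. Soc. 6 (1993).
\bibitem{GM2} W. T. Gowers and B. Maurey, \emph{Banach spaces with small spaces of operators}, Math. Ann. 307 (1997).
\bibitem{HK} B. Horv\'ath and T. Kania, \emph{Unital Banach algebras not isomorphic to Calkin algebras of separable Banach spaces}, arXiv:2101.09950.
\bibitem{KL} T. Kania and N. J. Laustsen, \emph{Ideal structure of the algebra of bounded operators acting on a Banach space}, Indiana Univ. Math. J. 66 (2017).
\bibitem{LS1} R. Liu and J. Shen, \emph{Inverse-limit detection envelopes as Calkin algebras}, arXiv:2609.32330.
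\bibitem{LS2} R. Liu and J. Shen, \emph{Duals of separable Banach spaces as Calkin algebras and universal ideal quotients}, arXiv:2609.32334.
\bibitem{MR} B. Maurey and H. P. Rosenthal, \emph{Normalized weakly null sequence with no unconditional subsequence}, Studia Math. 61 (1977).
\bibitem{Mo} P. Motakis, \emph{Separable spaces of continuous functions as Calkin algebras}, J. Amer. Math. Soc. 37 (2024).
\bibitem{MPB} P. Motakis and A. Pelczar-Barwacz, \emph{Reflexive Calkin algebras}, 2025.
\bibitem{MP} P. Motakis and D. Puglisi, \emph{The compact operators on $c_0$ as a Calkin algebra}, arXiv:2403.04137.
\bibitem{MPT} P. Motakis, D. Puglisi and A. Tolias, \emph{Algebras of diagonal operators of the form scalar-plus-compact are Calkin algebras}, arXiv:1711.01340.
\bibitem{MPZ} P. Motakis, D. Puglisi and D. Zisimopoulou, \emph{A hierarchy of Banach spaces with $C(K)$ Calkin algebras}, arXiv:1407.8073.
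\bibitem{OS} E. Odell and Th. Schlumprecht, \emph{The distortion problem}, Acta Math. 173 (1994).
\bibitem{Ta1} M. Tarbard, \emph{Hereditarily indecomposable, separable $\mathcal L_\infty$ Banach spaces with $\ell_1$ dual having few but not very few operators}, J. London Math. Soc. 85 (2012).
\bibitem{Ta2} M. Tarbard, \emph{Operators on Banach spaces of Bourgain--Delbaen type}, D.Phil. thesis, University of Oxford, arXiv:1309.7469.
\bibitem{WZ} P. Wang and Z. Zhu, \emph{Reflexive Banach space with scalar-plus-compact property}, arXiv:2612.20780.
\bibitem{Wi} G. Willis, \emph{The compact approximation property does not imply the approximation property}, Studia Math. 103 (1992).
\end{thebibliography}

\end{document}
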